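\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\title[Convergence of the Plefka expansion]{Convergence of the Plefka expansion under an operator norm condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
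We prove that the Plefka expansion of an Ising model converges as soon as the operator norm of the interaction matrix is below an absolute constant, uniformly in the number of spins and in the magnetizations. This gives exact mean-field equations for arbitrary couplings and fields. At high temperature, it justifies the resummations that lead to the Thouless--Anderson--Palmer and Parisi--Potters free energies.
\end{abstract}

\maketitle

\section{Introduction}

An Ising model on $N$ sites is a probability measure on $\{-1,1\}^N$ of the form
$$\frac1{\cZ(J,h)}\exp\Big(\frac12\sigma^tJ\sigma+h\cdot\sigma\Big),$$
where:
\begin{itemize}
\item the interaction $J$ is a real symmetric matrix, with entries of either sign,
\item the external field $h$ is an arbitrary vector of $\RR^N$.
\end{itemize}
Mean-field theory describes such a model by its vector of magnetizations $m$ rather than by $h$, through the Legendre transform
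\begin{equation}\label{eq:Phi}
\Phi(J,m)=\min_{h\in\RR^N}\big\{\log\cZ(J,h)-h\cdot m\big\},\qquad m\in(-1,1)^N.
\end{equation}

Plefka \cite{Ple82} expanded this function in powers of the inverse temperature at fixed $m$. For $J$ with zero diagonal, the series starts with
$$\Phi(\beta J,m)=S(m)+\frac\beta2m^tJm+\frac{\beta^2}4\sum_{i,j}J_{ij}^2(1-m_i^2)(1-m_j^2)+\cdots,$$
where $S(m)$ is the entropy of independent spins with means $m_i$. These three terms form the free energy proposed by Thouless, Anderson and Palmer (TAP) \cite{TAP77} for the Sherrington--Kirkpatrick (SK) model. Georges and Yedidia \cite{GY91} computed further orders, and Parisi and Potters \cite{PP95} resummed the series for orthogonal interaction matrices. It has since become a standard way to derive mean-field equations in physics and in inference, see \cite{Mai19}.

These derivations are formal, since they let $N$ go to infinity term by term. They raise the following question: \emph{is the radius of convergence bounded from below, uniformly in $N$ and $m$?} To our knowledge it has remained open, even for the SK model.

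Cluster expansions and the associated inversion theorems (see for instance \cite{JKT23}) rely on absolute summability, that is, on a bound for $\max_i\sum_j|J_{ij}|$. For the SK model this quantity has order $\sqrt N$. The closest earlier result is due to Bencs, Huang, Lee, Liu and Regts \cite{BHLLR25}. They show that the zero-field SK partition function has, with high probability, no zero in the disc $|\beta|<1-\varepsilon$, which gives convergence at the point $m=0$ for that model. The TAP equations and free energies have been established by other methods, as asymptotic statements for random couplings \cite{Tal11,Cha10,CPS23,FLS22}. A bound on the spectrum of $J$ is also known to imply functional inequalities \cite{BB19,EKZ22} and, for sparse models, the locality of the free energy \cite{MR26}. These last two groups of results do not control the series.

In this article we answer the question positively for every interaction matrix: the radius of convergence is at least $1/(C\|J\|)$, where $\|J\|$ is the operator norm and $C$ is an absolute constant. Two comments are in order.
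\begin{itemize}
\item The statement is optimal up to the value of $C$. Our constant is very large, and we do not determine the exact domain of convergence for the SK model.
\item The same statement at fixed $h$ is false. There, zeros of the partition function can lie at distance $O(N^{-1/2})$ from $\beta=0$ when $\|J\|=1$.
\end{itemize}

Our starting point is the method of Male, Mingo, P\'ech\'e and Speicher \cite{MMPS20} for the fluctuations of Wigner and deterministic matrices. They expand moments over quotient graphs and bound each graph by operator norms, following \cite{MS12}. Only cutting edges can produce an excess power of $N$, and a parity argument shows that the relevant graphs are Eulerian and so have none. The same mechanism operates here, because the Legendre transform removes the graphs with a cutting edge. Our task is to make it uniform in the order of the expansion.

Section \ref{Sec:results} contains the statements. In Section \ref{Sec:bounded} we bound, for complex interactions, the moments of a sequence of approximations of the Ising measure. In Section \ref{Sec:limit} we identify its limit and prove the theorems.

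\section{Presentation of the results}\label{Sec:results}

\subsection*{Notations on Ising measures}

For a matrix $A$ we denote by $\|A\|$ its operator norm, by $\|A\|_\HS$ its Hilbert--Schmidt norm, and by $A^\circ$ the matrix obtained by setting its diagonal to zero.

We use the following standard facts on exponential families. For $J$ real symmetric and $m\in(-1,1)^N$, the minimum in \eqref{eq:Phi} is attained at a unique point $h(J,m)$. It is real analytic in $(J,m)$, and it is the only field for which the Ising measure has mean $m$. We denote this measure by $\mu_{J,m}$ and its covariance matrix by $\chi=\chi(J,m)$. Then
\begin{equation}\label{eq:legendre}
\nabla_m\Phi=-h,\qquad \nabla_m^2\Phi=-\chi^{-1},\qquad \mathrm d_J\Phi[H]=\tfrac12\Tr\big[H(\chi+mm^t)\big].
\end{equation}
Moreover $\Phi$ is convex in $J$, and $\log\cZ(J,h)=\max_m\{h\cdot m+\Phi(J,m)\}$.

\begin{definition}
With $S(m)=\Phi(0,m)$, the \emph{Onsager term} is
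$$\Psi(J,m)=\Phi(J,m)-S(m)-\tfrac12\Tr\,J-\tfrac12m^tJ^\circ m.$$
We denote by $\Psi_k(J,m)$ the coefficient of $\beta^k$ in the Taylor series of $\Psi(\beta J,m)$ at $\beta=0$.
\end{definition}

By \eqref{eq:legendre} we have
\begin{equation}\label{eq:dPsi}
\mathrm d_J\Psi[H]=\frac12\Tr[H\chi^\circ],\qquad \Psi(J,m)=\frac12\int_0^1\Tr\big[J\chi^\circ(sJ,m)\big]\,\mathrm ds.
\end{equation}
In particular $\Psi_0=\Psi_1=0$, and $\Psi$ does not depend on the diagonal of $J$.

\subsection*{Statements on convergence}

\begin{theorem}\label{Th:main}
There is an absolute constant $C$ such that, for every $N$, the function $\Psi$ extends holomorphically to the complex symmetric matrices $J$ with $C\|J\|<1$ and the vectors $m\in\CC^N$ with $\|m\|_\infty<2$. In particular, on this domain
$$\Psi(J,m)=\sum_{k\geq2}\Psi_k(J,m).$$
Moreover, for every symmetric $J$, every $m\in(-1,1)^N$ and every $k\geq2$,
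\begin{gather*}
|\Psi_k(J,m)|\leq C^k\|J\|_\HS^2\|J\|^{k-2}\leq N(C\|J\|)^k,\\
\|\nabla_m\Psi_k(J,m)\|_\infty\leq(C\|J\|)^k,\qquad \|\nabla_m^2\Psi_k(J,m)\|\leq(C\|J\|)^k.
\end{gather*}
\end{theorem}

Differentiating term by term in \eqref{eq:legendre} gives mean-field equations to all orders, valid at each site.

\begin{corollary}\label{Cor:TAP}
Let $J$ be real symmetric with $\vartheta=C\|J\|<1$, and let $h\in\RR^N$. The mean $m$ and the covariance $\chi$ of the Ising measure satisfy
\begin{align*}
\operatorname{artanh}m_i&=h_i+\sum_{j\neq i}J_{ij}m_j+\sum_{k\geq2}\partial_{m_i}\Psi_k(J,m),\qquad i\in[N],\\
\chi^{-1}&=\operatorname{diag}\Big(\frac1{1-m_i^2}\Big)-J^\circ-\sum_{k\geq2}\nabla_m^2\Psi_k(J,m).
\end{align*}
Truncating either series after the order $n$ produces an error at most $\vartheta^{n+1}/(1-\vartheta)$, measured in operator norm for the second one.
\end{corollary}

\subsection*{Description of the coefficients}

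Our graphs are undirected and may have multiple edges. Unless otherwise stated they have no loop and no isolated vertex. For a graph $T=(V,E)$, the \emph{injective trace} is
$$\Tr^0[T(J)]=\sum_{\substack{\psi:V\to[N]\\ \mathrm{injective}}}J_\psi,\qquad J_\psi=\prod_{\{v,w\}\in E}J_{\psi(v)\psi(w)},$$
where edges are counted with multiplicity. We call $T$ a \emph{block} if it is connected and has no cutting vertex. A block with at least two edges is two-edge connected. The double edge is regarded as the cycle of length two, and $\mathrm{Aut}\,T$ is the group of permutations of $V$ that preserve $E$.

The next statement is a form of the classical diagrammatic description of the expansion, see \cite{VR74,GY91}.

\begin{proposition}\label{Prop:graphs}
There are bounded functions $\omega_T$ on $(-1,1)^V$, independent of $N$, such that for $k\geq2$
\begin{equation}\label{eq:graphs}
\Psi_k(J,m)=\sum_T\frac1{|\mathrm{Aut}\,T|}\sum_{\substack{\psi:V\to[N]\\ \mathrm{injective}}}\omega_T(m\circ\psi)\,J_\psi.
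\end{equation}
The first sum is over the isomorphism classes of blocks with $k$ edges. For the cycle of length $k$ we have $\omega_T(m)/|\mathrm{Aut}\,T|=\frac1{2k}\prod_v(1-m_v^2)$.
\end{proposition}

Theorem \ref{Th:main} allows us to take limits in \eqref{eq:graphs} graph by graph. We do so for the two usual families of spin glasses.

\begin{hypothesis}\label{hyp:X}
The real symmetric $N\times N$ random matrix $X$ is of one of the following types.
\begin{enumerate}
\item It has zero diagonal and the variables $\sqrt NX_{ij}$, $i<j$, are i.i.d. Their law is fixed, centered, of variance one, and either Gaussian or compactly supported. We then set $\kappa_2=1$ and $\kappa_k=0$ for $k\geq3$.
\item It equals $O\Lambda O^t$, where $O$ is Haar orthogonal and $\Lambda$ is deterministic and diagonal with $\|\Lambda\|\leq3$. The empirical spectral distribution of $\Lambda$ has a limit, with free cumulants $\kappa_k$.
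\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{Th:random}
Let $X$ satisfy Hypothesis \ref{hyp:X}, let $\beta$ be real with $|\beta|\leq1/(6C)$, and set $q(m)=\frac1N\sum_im_i^2$. Then, almost surely,
$$\sup_{m\in(-1,1)^N}\bigg|\frac1N\Psi(\beta X,m)-\sum_{k\geq2}\frac{\kappa_k}{2k}\beta^k\big(1-q(m)\big)^k\bigg|\underset{N\to\infty}\longrightarrow0.$$
\end{theorem}

In the first case the sum is the TAP correction $\beta^2(1-q)^2/4$, and in the second it is the correction of Parisi and Potters. Since the convergence is uniform in $m$, the resulting variational formula for $\frac1N\log\cZ(\beta X,h)$ holds simultaneously for all fields, including those that depend on $X$.

\begin{example}\label{Ex}
\begin{enumerate}
\item For $N=2$, $m=0$ and $J$ with zero diagonal, we have $\Psi(\beta J,0)=\log\cosh(\beta J_{12})$. The radius of convergence is $\pi/(2\|J\|)$, so only the constant can be improved in Theorem \ref{Th:main}.
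\item Consider a star with center $0$ and $M$ leaves, with $J_{0j}=M^{-1/2}$, $h_0=0$ and $h_j=1$. Then $\|J\|=1$, and for real $\theta$
$$\cZ(\mathrm i\theta J,h)=2^{M+1}\,\mathrm{Re}\big[\cosh(1+\mathrm i\theta/\sqrt M)^M\big].$$
This vanishes at a point $\theta\sim\pi/(2\sqrt M\tanh1)$. Hence the expansion at fixed field has no uniform radius of convergence.
\end{enumerate}
\end{example}

\section{Boundedness of moments}\label{Sec:bounded}

\subsection{General scheme}

By \cite{MS12}, the sum over all vertex labelings of a two-edge connected graph of matrices is at most $N$ times the product of their operator norms. Quotients of such graphs are again two-edge connected, so the bound passes to injective traces, up to a constant, by M\"obius inversion as in \cite{MMPS20}. This explains the order $N\|J\|^k$ in \eqref{eq:graphs}, and also its failure in Example \ref{Ex}(2), where the expansion contains trees. But adding absolute values loses a power of $k!$, so the graphs have to be summed before they are estimated. We proceed in three steps.
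\begin{enumerate}
\item[i)] In zero field, parity makes all the graphs Eulerian, that is, quotients of unions of cycles. We encode the identifications of vertices by a random diagonal matrix $D_z$. The cycles become traces $\Tr(D_zJ)^k$ and sum to a determinant. This represents the model as a mixture of Gaussians with small covariances (Lemma \ref{Lem:mixture}).
\item[ii)] For general $m$ we restore parity by taking two copies of the model. Given their sum, their difference is a zero-field model. Hence $\mu_{J,m}$ is a fixed point of a quadratic map which preserves the mean and does not involve $h$.
\item[iii)] The iterates of this map are indexed by binary trees. By Lemma \ref{Lem:gauss}, a Gaussian with small covariance acts as a bounded perturbation of the variables. The effect of a generation at distance $j$ from a vertex is an average over $2^j$ descendants, which makes these perturbations summable.
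\end{enumerate}

\subsection{Gaussian functionals and the zero-field model}

Let $I$ be a finite set. For $z\in\CC^I$ we write $D_z=\operatorname{diag}(z)$. For a polynomial $P$ on $\CC^I$ we set $\|P\|_\DD=\sup\{|P(x)|:\|x\|_\infty\leq1\}$. We say that $P$ is \emph{multi-affine} (resp.\ \emph{multi-quadratic}) if it has degree at most one (resp.\ two) in each variable. A function on $\{-1,1\}^I$ is always identified with its multi-affine extension.

For complex symmetric matrices $\Gamma$ and $J$ indexed by $I$, we define
$$\G_\Gamma[P]=\Big(\exp\Big(\frac12\sum_{i,j}\Gamma_{ij}\partial_i\partial_j\Big)P\Big)(0),\qquad \langle P\rangle_J=\frac{\E[P(\sigma)e^{\sigma^tJ\sigma/2}]}{\E[e^{\sigma^tJ\sigma/2}]},$$
where $\sigma$ is uniform on $\{-1,1\}^I$. Thus $\G_\Gamma$ is given by the Wick formula with covariance $\Gamma$. For any rectangular matrix $B$ we have
\begin{equation}\label{eq:push}
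\G_\Gamma[P\circ B]=\G_{B\Gamma B^t}[P].
\end{equation}
If $P$ is multi-affine, then $\G_\Gamma[P]$ does not depend on the diagonal of $\Gamma$.

We use the following elementary fact repeatedly.

\begin{lemma}\label{Lem:circle}
Let $\rho>0$ and let $(b_k)_{k\geq1}$ be complex numbers such that $\alpha=\sum_k|b_k|\rho^{-k}\leq1/2$. There is a probability measure on the circle $|z|=\rho$ under which $z^k$ has mean $b_k$ for all $k\geq1$. Its density with respect to the uniform measure is at least $1-2\alpha$.
\end{lemma}

\begin{proof}
Take the density $1+2\,\mathrm{Re}\sum_kb_kz^{-k}$.
\end{proof}

The next two lemmas are proved in Section \ref{Sec:twolemmas}.

\begin{lemma}\label{Lem:mixture}
Let $J$ be complex symmetric with $\|J\|\leq1/50$. Then $\E[e^{\sigma^tJ\sigma/2}]\neq0$. Moreover there is a random complex symmetric matrix $\Gamma$, with $\|\Gamma\|\leq400\|J\|$, such that $\langle P\rangle_J=\E\,\G_\Gamma[P]$ for all multi-affine $P$.
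\end{lemma}

\begin{lemma}\label{Lem:gauss}
There is an absolute constant $\gamma\in(0,1)$ such that $|\G_\Gamma[P]|\leq\|P\|_\DD$ whenever $\|\Gamma\|\leq\gamma$ and $P$ is multi-quadratic.
\end{lemma}

\subsection{The recombination map}

Let $J$ be a complex symmetric $N\times N$ matrix with $\|J\|\leq1/100$. For two vectors $x,y$ we set, coordinate by coordinate,
\begin{equation}\label{eq:up}
u=\frac{x+y}2,\qquad p=\frac{1-xy}2.
\end{equation}
When $x,y\in\{-1,1\}^N$, the vector $p$ is the indicator of the set where they differ. For a function $f$ and a complex measure $\mu$ of mass one on $\{-1,1\}^N$, we define
$$(Kf)(x,y)=\big\langle f(u+D_p\sigma)\big\rangle_{2D_pJD_p},\qquad (\cR\mu)(f)=(\mu\otimes\mu)(Kf).$$
For real $J$, the map $\cR$ is the nonlinear block dynamics of Caputo and Sinclair \cite{CS24}. It preserves the mass and the mean, because $\langle\sigma_i\rangle=0$ by symmetry.

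Suppose that $J$ is real and that $x,y$ are independent with law $\mu_{J,m}$. The pairs with a given half-sum $u$ are the pairs $u\pm D_p\sigma$, and their total energy is $u^tJu+2h\cdot u+\sigma^tD_pJD_p\sigma$. Therefore
\begin{equation}\label{eq:fixed}
(Kf)(x,y)=\E[f(x)\mid x+y],\qquad \cR\mu_{J,m}=\mu_{J,m}.
\end{equation}

For $m\in\CC^N$, let $\pi_m$ be the complex product measure with mean $m$, so that $\pi_m(f)=f(m)$. The following bound is the main result of this section.

\begin{proposition}\label{Prop:bounded}
There is an absolute constant $c>0$ such that, if $\|J\|\leq c$ and $\|m\|_\infty\leq2$, then for all $\ell\geq0$ and all multi-affine $f$
$$\big|(\cR^\ell\pi_m)(f)\big|\leq\sup\big\{|f(x)|:x\in\CC^N,\ \|x-m\|_\infty\leq1\big\}.$$
\end{proposition}

\subsubsection{Encoding of one generation}

We label the vertices of the binary tree by words $w$ in $0$ and $1$, of length $|w|$. Let $I_\ell=\{0,1\}^\ell\times[N]$, and let $J_\ell$ be the block diagonal matrix indexed by $I_\ell$ made of $2^\ell$ copies of $J$. For $x\in\CC^{I_{\ell+1}}$, we define $u,p\in\CC^{I_\ell}$ by applying \eqref{eq:up} to each pair $(x_{v0},x_{v1})$ with $|v|=\ell$.

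By induction we have $(\cR^\ell\mu)(f)=\mu^{\otimes2^\ell}(F_\ell)$, where $F_0=f$ and
\begin{equation}\label{eq:Fcube}
F_{\ell+1}(x)=\big\langle F_\ell(u+D_p\sigma)\big\rangle_{2D_pJ_\ell D_p},\qquad x\in\{-1,1\}^{I_{\ell+1}}.
\end{equation}

We need the multi-affine extension of \eqref{eq:Fcube}. For a polynomial $Q$ on $\CC^{I_\ell}$, let $Q^\flat$ be obtained from $Q$ by deleting every monomial that is not multi-affine. For $d\in\CC^{I_\ell}$ such that $\|2D_dJ_\ell D_d\|\leq1/50$, we set
$$L_d[Q]=\big\langle Q^\flat(D_d\sigma)\big\rangle_{2D_dJ_\ell D_d}.$$
Let $\widehat L_d[Q]$ be the multi-affine function of $d$ that agrees with $L_d[Q]$ on $\{0,1\}^{I_\ell}$. For $x\in\CC^{I_{\ell+1}}$ we define the linear functional
\begin{equation}\label{eq:M}
M_x[Q]=\prod_{j\in I_\ell}\big(1-u_jp_j\,\partial_{\xi_j}\partial_{d_j}\big)\,\widehat L_d\big[Q(\xi+\cdot)\big]\Big|_{\xi=0,\ d=p}.
\end{equation}
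For each $j$, this expression is a linear combination of $1$, $p_j$ and $u_jp_j$. Hence $M_x[Q]$ is multi-quadratic in $x$ for every $Q$.

We claim that
\begin{equation}\label{eq:Frec}
F_{\ell+1}(x)=M_x\big[F_\ell(u+\cdot)\big],\qquad x\in\CC^{I_{\ell+1}}.
\end{equation}
Indeed, $\widehat L_p[F_\ell(u+\cdot)]$ is a multi-affine polynomial in $(u,p)$ that coincides with \eqref{eq:Fcube} on the cube. The product in \eqref{eq:M} deletes from it the monomials divisible by some $u_jp_j$. These monomials vanish on the cube, and the remaining ones are multi-affine in $x$.

\begin{lemma}\label{Lem:step}
There is an absolute constant $c>0$ such that, if $\|J\|\leq c$ and $\|x\|_\infty\leq3$, then $|M_x[P\circ B]|\leq\|P\|_\DD$ for every multi-quadratic $P$ and every rectangular matrix $B$ with $\|B\|\leq12$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{Prop:bounded}, assuming Lemma \ref{Lem:step}]
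We introduce a separate variable $a_w\in\CC^N$ for each vertex of the tree. For $\zeta\in\CC^{I_\ell}$ and $|w|\leq\ell$, let $(A_\ell\zeta)_w$ be the average of the $\zeta_v$ over the $2^{\ell-|w|}$ words $v$ of length $\ell$ that begin with $w$. We define polynomials $\widetilde F_\ell$ in $a=(a_w)_{|w|\leq\ell}$ by $\widetilde F_0=f$ and
$$\widetilde F_{\ell+1}(a,x)=M_x\big[\widetilde F_\ell(a+A_\ell\,\cdot)\big],$$
where $x$ stands for the variables at depth $\ell+1$. By induction they are multi-quadratic. Since $A_{\ell+1}x=(A_\ell u,x)$, it also follows by induction from \eqref{eq:Frec} that $\widetilde F_\ell\circ A_\ell=F_\ell$. In particular
\begin{equation}\label{eq:center}
(\cR^\ell\pi_m)(f)=F_\ell(m,\dots,m)=\widetilde F_\ell(m,\dots,m).
\end{equation}

Set $r_j=(3/4)^j$ and $\delta_j=r_j-r_{j+1}=r_j/4$, and consider the polydiscs
$$\Delta_\ell=\big\{a:\ \|a_w-m\|_\infty\leq r_{\ell-|w|}\text{ for all }|w|\leq\ell\big\}.$$
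Let $(a,x)\in\Delta_{\ell+1}$, so that $\|x\|_\infty\leq3$. We put
$$P(\eta)=\widetilde F_\ell\big((a_w+\delta_{\ell-|w|}\eta_w)_w\big),\qquad (B\zeta)_w=\delta_{\ell-|w|}^{-1}(A_\ell\zeta)_w.$$
Then $\widetilde F_{\ell+1}(a,x)=M_x[P\circ B]$ and $\|P\|_\DD\leq\sup_{\Delta_\ell}|\widetilde F_\ell|$. Averaging over disjoint groups of $2^j$ coordinates has operator norm $2^{-j/2}$, so
$$\|B\|^2\leq\sum_{j\geq0}2^{-j}\delta_j^{-2}=16\sum_{j\geq0}(8/9)^j=144.$$
Lemma \ref{Lem:step} gives $\sup_{\Delta_{\ell+1}}|\widetilde F_{\ell+1}|\leq\sup_{\Delta_\ell}|\widetilde F_\ell|$. Hence \eqref{eq:center} is bounded by $\sup_{\Delta_0}|f|$.
\end{proof}

\subsubsection{Proof of Lemma \ref{Lem:step}}

We choose
$$R'=360/\gamma,\qquad R=2R'+11,\qquad c=\frac{\gamma}{800\cdot48^2R^4}.$$
In particular $2R^2c\leq1/50$. Assume that $\|P\|_\DD\leq1$ and set
$$g(\eta,d)=L_d\big[P(\eta+B\,\cdot)\big].$$
This function is multi-quadratic in $\eta$. By Lemma \ref{Lem:mixture} it is holomorphic in $d$ near the polydisc $\|d\|_\infty\leq R$.

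We first bound $g$ for $\|\eta\|_\infty\leq1/2$ and $\|d\|_\infty\leq R$. By Lemma \ref{Lem:circle} there are independent variables $\theta_j$ of modulus $2$ with $\E\theta_j=1$ and $\E\theta_j^k=0$ for $k\geq2$. They satisfy $Q^\flat(\zeta)=\E\,Q(D_\theta\zeta)$ for every polynomial $Q$. Lemma \ref{Lem:mixture} and \eqref{eq:push} then yield
$$g(\eta,d)=\E\,\G_{\Gamma'}\big[P(\eta+\tfrac12\,\cdot)\big],\qquad \Gamma'=(2BD_\theta D_d)\,\Gamma\,(2BD_\theta D_d)^t,$$
where $\|\Gamma\|\leq800R^2c$. Thus $\|\Gamma'\|\leq(48R)^2\,800R^2c=\gamma$, and Lemma \ref{Lem:gauss} gives $|g(\eta,d)|\leq1$.

Next, let $\widehat g$ be the multi-affine interpolation of $g$ in the variable $d$ on $\{0,1\}^{I_\ell}$. The functional $\varphi\mapsto(1-t)\varphi(0)+t\varphi(1)$ sends $z^k$ to $t$ for all $k\geq1$. If $|t|\leq(R-1)/2$, Lemma \ref{Lem:circle} shows that it acts on holomorphic functions as a probability measure on the circle of radius $R$. Using this in each coordinate, we obtain
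$$|\widehat g(\eta,d)|\leq1\qquad\text{for }\|\eta\|_\infty\leq1/2,\quad\|d\|_\infty\leq R'+5.$$

Finally, $\widehat g$ is affine in each $d_j$, so the product in \eqref{eq:M} acts on $\widehat g(B\xi,d)$ as $\exp(-\sum_ju_jp_j\partial_{\xi_j}\partial_{d_j})$. We have $|u_j|\leq3$ and $|p_j|\leq5$. The multi-quadratic polynomial $\widetilde g(\eta,e)=\widehat g(\eta/2,p+R'e)$ therefore satisfies $\|\widetilde g\|_\DD\leq1$, and by \eqref{eq:push}
$$M_x[P\circ B]=\G_\Sigma[\widetilde g],\qquad \Sigma=-\frac2{R'}\begin{pmatrix}0&BD_uD_p\\ D_pD_uB^t&0\end{pmatrix}.$$
Since $\|\Sigma\|\leq360/R'=\gamma$, a second application of Lemma \ref{Lem:gauss} concludes the proof. \qed

\subsection{The Gaussian analysis}\label{Sec:twolemmas}

\subsubsection{Proof of Lemma \ref{Lem:mixture}}

We begin with a representation in the spirit of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. By Lemma \ref{Lem:circle} there is a probability measure $\nu$ on the circle of radius $3$ with moments $1/(2k-1)!!$. In one variable, $\int\G_z[x^n]\,\mathrm d\nu(z)$ then equals $1$ for $n$ even and $0$ for $n$ odd. Hence, for every polynomial $P$,
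\begin{equation}\label{eq:signs}
\E\,P(\sigma)=\int\G_{D_z}[P]\,\mathrm d\nu^{\otimes I}(z).
\end{equation}

For $\|z\|_\infty\leq15$ we have $\|D_zJ\|\leq3/10$, and we set
$$W(z)=\exp\Big(\sum_{k\geq1}\frac{\Tr(D_zJ)^k}{2k}\Big),\qquad \Xi(z)=(1-D_zJ)^{-1}D_z.$$
Thus $W(z)=\det(1-D_zJ)^{-1/2}$, the matrix $\Xi(z)$ is symmetric, and
\begin{equation}\label{eq:tilt}
\sum_{n\geq0}\frac1{n!}\G_{D_z}\big[P(x)(x^tJx/2)^n\big]=W(z)\,\G_{\Xi(z)}[P].
\end{equation}
To check \eqref{eq:tilt}, replace $J$ by $sJ$. For $z$ positive, $J$ real and $s$ small it is a Gaussian integral. The coefficients of $s^n$ on both sides are polynomials in $(z,J)$, so they agree identically. The right-hand side is holomorphic for $|s|<10/3$, so the series converges at $s=1$, uniformly in $z$.

Let $\mathcal A$ be the space of continuous functions on $\{\|z\|_\infty\leq15\}$ that are holomorphic in the interior, and put $\lambda(\varphi)=\int\varphi W\,\mathrm d\nu^{\otimes I}$ for $\varphi\in\mathcal A$. By \eqref{eq:signs} and \eqref{eq:tilt},
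\begin{equation}\label{eq:lambda}
\E\big[P(\sigma)e^{\sigma^tJ\sigma/2}\big]=\lambda\big(\G_{\Xi(\cdot)}[P]\big).
\end{equation}

We now show that $\lambda$ acts on $\mathcal A$ as a multiple of a probability measure. For this we run a heat bath dynamics in which each complex conditional law is replaced by a positive one, an idea that appears in the numerical work of Salcedo \cite{Sal16}. Let $z^{(i)}$ be $z$ with its $i$-th coordinate set to zero. The formula for a rank one perturbation of a determinant gives
$$W(z)=W(z^{(i)})(1-z_ig_i)^{-1/2},\qquad g_i=\big[J(1-D_{z^{(i)}}J)^{-1}\big]_{ii},$$
with $|g_i|\leq1/35$. For $|z_i|=3$, the factor $(1-z_ig_i)^{-1/2}$ is within $1/10$ of $1$. We may thus define an operator on $\mathcal A$ by
$$Q_i\varphi=\frac{\int\varphi\,(1-z_ig_i)^{-1/2}\,\mathrm d\nu(z_i)}{\int(1-z_ig_i)^{-1/2}\,\mathrm d\nu(z_i)},$$
and Fubini's theorem gives $\lambda(Q_i\varphi)=\lambda(\varphi)$.

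For fixed $z^{(i)}$, the numbers $b_k=Q_i(z_i^k)$ satisfy $|b_k|\leq\frac{11}9\,3^k$, so that $\sum_k|b_k|15^{-k}<1/3$. By Lemma \ref{Lem:circle}, $Q_i$ coincides on $\mathcal A$ with a Markov kernel which resamples $z_i$ on the circle of radius $15$ with a density at least $1/3$. The product $Q$ of these kernels, in any fixed order, dominates $3^{-|I|}$ times the uniform measure on the torus of radius $15$.

By Doeblin's theorem there is a probability measure $\varpi$ on this torus such that $Q^n\varphi\to\varpi(\varphi)$ uniformly. For $\varphi\in\mathcal A$, the convergence extends to the polydisc by the maximum principle. Hence $\lambda(\varphi)=\lambda(1)\varpi(\varphi)$.

In \eqref{eq:lambda}, take for $P$ the indicator of one configuration. The left-hand side is nonzero, so $\lambda(1)=\E[e^{\sigma^tJ\sigma/2}]$ is nonzero. We conclude that $\langle P\rangle_J=\int\G_{\Xi(z)}[P]\,\mathrm d\varpi(z)$ for all $P$. If $P$ is multi-affine, we may replace $\Xi(z)$ by
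$$\Gamma=\Xi(z)-D_z=D_zJ(1-D_zJ)^{-1}D_z,$$
whose norm is at most $\frac{10}7\,15^2\|J\|\leq400\|J\|$. \qed

\subsubsection{Proof of Lemma \ref{Lem:gauss}}

Let first $P$ be multi-affine and homogeneous of degree $2n\geq2$, with $\|P\|_\DD\leq1$. We claim that
\begin{equation}\label{eq:H}
H:=\sup_{\|\Gamma\|\leq1}|\G_\Gamma[P]|\leq C_0^n,\qquad C_0=2400^2.
\end{equation}
The number $H$ is finite and we may assume $H\geq1$. We shall bound $H$ in terms of $\sqrt H$.

Let $J$ be real symmetric with $\|J\|\leq1$, and set $\varphi(s)=\langle P\rangle_{sJ/400}$. By Lemma \ref{Lem:mixture}, $\varphi$ is holomorphic near the closed unit disc and bounded on it by $H$. For real $s$ it is an expectation under a probability measure on the cube, so $|\varphi(s)|\leq1$. The two-constants theorem, applied in each half-disc, gives
$$|\varphi(s)|\leq H^{\frac2\pi\left|\arg\frac{1+s}{1-s}\right|}\leq\sqrt H\qquad\text{for }|s|=1/3,$$
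because $2\arcsin(1/3)<\pi/4$.

On the other hand, $\E[P(\sigma)(\sigma^tJ\sigma/2)^j]$ vanishes for $j<n$. For $j=n$, the $n$ factors must pair the $2n$ variables of a monomial of $P$, so it equals $n!\,\G_J[P]$. The coefficient of $s^n$ in $\varphi$ is therefore $400^{-n}\G_J[P]$, and Cauchy's inequality yields
$$|\G_J[P]|\leq1200^n\sqrt H.$$
Now let $\Gamma$ be complex symmetric with $\|\Gamma\|\leq1$, and apply this bound to $J=(e^{-\mathrm it}\Gamma+e^{\mathrm it}\overline\Gamma)/2$ for real $t$. The coefficient of $e^{-\mathrm int}$ in $\G_J[P]$ is $2^{-n}\G_\Gamma[P]$. Hence $H\leq2400^n\sqrt H$, which proves \eqref{eq:H}.

We next sum over the degrees as in Bohr's theorem on power series \cite{Boh14}. Let $P$ be multi-affine with $\|P\|_\DD\leq1$, and let $P_d$ be its homogeneous components. Carath\'eodory's inequality for $s\mapsto P(sx)$ gives $\|P_d\|_\DD\leq2(1-|P_0|)$ for $d\geq1$. If $C_0\|\Gamma\|\leq1/3$, then by \eqref{eq:H}
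$$|\G_\Gamma[P]|\leq|P_0|+2(1-|P_0|)\sum_{n\geq1}3^{-n}=1.$$

Finally, let $P$ be multi-quadratic. With a vector $\varepsilon$ of independent uniform signs, set
$$P'(x,y)=\E\,P\Big(\frac{x+y}4+\mathrm iD_\varepsilon\frac{x-y}4\Big).$$
This operation replaces $x_j$ by $(x_j+y_j)/4$ and $x_j^2$ by $x_jy_j/4$. So $P'$ is multi-affine, $\|P'\|_\DD\leq\|P\|_\DD$ and $P(x)=P'(2x,2x)$. By \eqref{eq:push}, $\G_\Gamma[P]=\G_{\Gamma'}[P']$ with $\|\Gamma'\|\leq8\|\Gamma\|$. The lemma follows with $\gamma=1/(24C_0)$. \qed

\section{Characterization of the limit}\label{Sec:limit}

\subsection{Holomorphic extension of the Ising measure}

With $c$ as in Proposition \ref{Prop:bounded}, let $\cU$ be the set of complex pairs $(J,m)$ such that $J$ is symmetric, $\|J\|<c$ and $\|m\|_\infty<2$.

\begin{proposition}\label{Prop:extension}
The map $(J,m)\mapsto\mu_{J,m}$ extends holomorphically to $\cU$. The extension satisfies $|\mu_{J,m}(f)|\leq\sup_{\|x\|_\infty\leq3}|f(x)|$ for every multi-affine $f$.
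\end{proposition}

\begin{proof}
Fix $N$. We first show that $\cR^\ell\pi_m\to\mu_{J,m}$ for real $(J,m)$ in a neighborhood of $(0,0)$, which may depend on $N$.

A measure of mass one and mean $m$ is determined by the vector $y=(\mu(x_A))_{|A|\geq2}$, where $x_A=\prod_{i\in A}x_i$. In these coordinates $\cR$ is a smooth function of $(J,m,y)$. For $J=0$ it is given by
$$(\cR\mu)(x_A)=2^{-|A|}\sum_{A'\subset A}\mu(x_{A'})\,\mu(x_{A\setminus A'}).$$
Its differential in $y$ at $(0,0,0)$ is thus diagonal, with entries $2^{1-|A|}\leq1/2$. Hence there is $\varepsilon>0$ such that $\cR$ is $3/4$-Lipschitz on $\{\|y\|_\infty\leq3\varepsilon\}$ for all small $(J,m)$. For $(J,m)$ small enough, both $\pi_m$ and the fixed point $\mu_{J,m}$ of \eqref{eq:fixed} lie in $\{\|y\|_\infty\leq\varepsilon\}$. The iterates then stay in the larger ball and converge to $\mu_{J,m}$.

By Proposition \ref{Prop:bounded}, the maps $(J,m)\mapsto\cR^\ell\pi_m$ form a bounded family of holomorphic maps on $\cU$. By Montel's theorem a subsequence has a holomorphic limit, which satisfies the stated bound. It agrees with $\mu_{J,m}$ at the real points near $(0,0)$. By real analyticity, it agrees with it at all real points of $\cU$ with $m\in(-1,1)^N$.
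\end{proof}

\subsection{Computation of the covariance and proof of Theorem \ref{Th:main}}

By Proposition \ref{Prop:extension}, $\chi$ extends holomorphically to $\cU$. We extend $\Psi$ by the integral in \eqref{eq:dPsi}. The first identity of \eqref{eq:dPsi} persists by analytic continuation.

\begin{lemma}\label{Lem:cov}
There is an absolute constant $C_1$ such that $\|\chi^\circ(J,m)\|\leq C_1\|J\|$ on $\cU$.
\end{lemma}

\begin{proof}
In the real case $\chi=\frac12\E[(x-y)(x-y)^t]$ for two independent samples. Conditioning on $x+y$ as in \eqref{eq:fixed}, we get
$$\chi^\circ=2(\mu_{J,m}\otimes\mu_{J,m})(Y),\qquad Y(x,y)=D_p\big(\langle\sigma\sigma^t\rangle_{2D_pJD_p}\big)^\circ D_p.$$
This identity extends to $\cU$ by analytic continuation.

The formula for $Y$ makes sense for complex $x,y$ in the polydisc of radius $7$, where $\|p\|_\infty\leq25\leq R$. By Lemma \ref{Lem:mixture} the middle factor is $(\E\,\Gamma)^\circ$, whose norm is at most $2\cdot400\|2D_pJD_p\|$. So $Y$ is holomorphic on this polydisc, with $\|Y\|\leq1600\cdot25^4\|J\|$.

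Affine interpolation between the points $\pm1$, evaluated at a point $t$ with $|t|\leq3$, sends $z^k$ to $t$ or to $1$. By Lemma \ref{Lem:circle} it is given by a probability measure on the circle of radius $7$. Hence the multi-affine function that agrees with $Y$ on the cube satisfies the same bound on the polydisc of radius $3$. It remains to apply Proposition \ref{Prop:extension}, in $x$ and then in $y$, to $v^tYw$ for unit vectors $v$ and $w$.
\end{proof}

Decreasing $c$, we assume that $C_1c\leq1/4$. In the three estimates below, $J$ is complex symmetric with $\|J\|\leq c/2$.

\subsubsection{The Onsager term}
Let $\mathcal L=\mathrm d_J\chi^\circ$, a linear operator on symmetric matrices. By Lemma \ref{Lem:cov} and Cauchy's inequality, $\|\mathcal LH\|\leq2C_1\|H\|$. By \eqref{eq:dPsi}, the form $\Tr[H'\mathcal LH]$ is twice the Hessian of $\Psi$ in $J$, so it is symmetric.

The adjoint of $\mathcal L$ for the Hilbert--Schmidt product is therefore $H\mapsto\overline{\mathcal L\overline H}$, and it obeys the same bound. Consequently the spectral radius of $\mathcal L^*\mathcal L$ is at most $4C_1^2$, which means that $\|\mathcal LH\|_\HS\leq2C_1\|H\|_\HS$. Integrating from $0$ to $J$ gives $\|\chi^\circ\|_\HS\leq2C_1\|J\|_\HS$, and by \eqref{eq:dPsi}
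\begin{equation}\label{eq:b1}
|\Psi(J,m)|\leq C_1\|J\|_\HS^2.
\end{equation}

\subsubsection{The gradient}
Let $J'$ be obtained from $J$ by setting its $i$-th row and column to zero. Then $\|J'\|\leq\|J\|$, and $\Psi(J',m)$ does not depend on $m_i$. The matrix $J-J'$ has rank at most two, so its trace norm is at most $4\|J\|$. Integrating \eqref{eq:dPsi} from $J'$ to $J$ gives $|\Psi(J,m)-\Psi(J',m)|\leq2C_1\|J\|^2$ for $\|m\|_\infty<2$. By Cauchy's inequality in $m_i$,
\begin{equation}\label{eq:b2}
|\partial_{m_i}\Psi(J,m)|\leq2C_1\|J\|^2,\qquad\|m\|_\infty\leq1.
\end{equation}

\subsubsection{The Hessian}
Let $\chi_0=\operatorname{diag}(1-m_i^2)=\chi-\chi^\circ$. In the real case \eqref{eq:legendre} gives $\nabla_m^2\Psi+J^\circ=\chi_0^{-1}-\chi^{-1}$. Hence, on all of $\cU$,
$$\chi\,(\nabla_m^2\Psi+J^\circ)\,\chi_0=\chi^\circ.$$
On the torus where $|m_i|=3/2$ for all $i$, the singular values of $\chi_0$ are at least $5/4$, so those of $\chi$ are at least $1$. This gives $\|\nabla_m^2\Psi+J^\circ\|\leq C_1\|J\|$ on the torus. By the maximum principle,
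\begin{equation}\label{eq:b3}
\|\nabla_m^2\Psi(J,m)\|\leq(C_1+2)\|J\|,\qquad\|m\|_\infty\leq1.
\end{equation}

Now let $J\neq0$ be any symmetric matrix. We apply \eqref{eq:b1}, \eqref{eq:b2} and \eqref{eq:b3} to $\beta J$ on the circle $|\beta|=c/(2\|J\|)$. Cauchy's inequality in $\beta$ gives the three bounds of Theorem \ref{Th:main}, for a large enough absolute constant $C\geq2/c$. \qed

\subsection{Computation of the weights $\omega_T$}

We now prove Proposition \ref{Prop:graphs}. We may assume that $J$ has zero diagonal, and we regard $\Psi$ as a power series in the $J_{ij}$, $i<j$. For a graph $T=(V,E)$, let $\omega_T(m)$ be the coefficient of $\prod_{e\in E}J_e$ for the model on $V$. It is bounded on $(-1,1)^V$ by Theorem \ref{Th:main}. A spin without interaction does not affect $\Psi$, and each monomial of shape $T$ comes from $|\mathrm{Aut}\,T|$ injective maps. So \eqref{eq:graphs} holds with a sum over all graphs with $k$ edges.

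Suppose that $V=V'\cup V''$, where $V'$ and $V''$ share at most one vertex $o$. Let $J=J'+J''$, with $J'$ supported on $V'$ and $J''$ on $V''$. Denote by $\mu'$ and $\mu''$ the corresponding Ising measures with means given by $m$, and consider
$$\frac{\mu'(\sigma_{V'})\,\mu''(\sigma_{V''})}{(1+m_o\sigma_o)/2},$$
where the denominator is omitted if there is no common vertex. This is a probability measure with marginals $\mu'$ and $\mu''$. It is also an Ising measure with interaction $J$, so it equals $\mu_{J,m}$. By \eqref{eq:dPsi} we get $\Psi(J,m)=\Psi(J',m)+\Psi(J'',m)$. Thus $\omega_T=0$ unless $T$ is a block.

It remains to treat the cycles. Put $v_j=1-m_j^2$. For two spins we have
$$4\mu_{J,m}(\sigma)=(1+m_1\sigma_1)(1+m_2\sigma_2)+\chi_{12}\sigma_1\sigma_2$$
and $4J_{12}=\sum_\sigma\sigma_1\sigma_2\log\mu_{J,m}(\sigma)$. It follows that $\chi_{12}=v_1v_2J_{12}+O(J_{12}^2)$. Since $\partial\Psi/\partial J_{ij}=\chi_{ij}$, the double edge has weight $v_1v_2/2$, and it has two automorphisms.

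For the cycle $1,\dots,k$ with $k\geq3$, the weight is the coefficient of $J_{12}\cdots J_{k-1,k}$ in $\chi_{1k}$ when $J_{1k}=0$. By the gluing formula above, the spins then form a Markov chain whose consecutive pairs have the two-spin laws. Hence $\chi_{1k}=v_1\prod_{j<k}(\chi_{j,j+1}/v_j)$, and $\omega_T=v_1\cdots v_k$. This cycle has $2k$ automorphisms. \qed

\subsection{Asymptotic formula for random interactions}

We finally prove Theorem \ref{Th:random}. For a block $T$ with $k\geq2$ edges, we have
\begin{equation}\label{eq:traffic}
\frac1N\E\,\Tr^0[T(X)]\underset{N\to\infty}\longrightarrow\begin{cases}\kappa_k&\text{if $T$ is a cycle,}\\0&\text{otherwise.}\end{cases}
\end{equation}

For a Wigner matrix, the expectation vanishes if some edge has multiplicity one, and it is $O(N^{|V|-k/2})$ otherwise. A block with $|V|\geq3$ has at least $|V|$ distinct edges, so it contributes $O(1)$. For $|V|=2$, only the double edge has order $N$, and it gives $N-1$.

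For the second type of matrices, \eqref{eq:traffic} is a case of the known formula for their limiting traffic distribution. For a connected graph, the limit is the product of the free cumulants indexed by the lengths of its cycles if every edge lies in exactly one cycle, and it is zero otherwise. See \cite{GJKP26,Mai19}, and \cite{CDM24} for the earlier unitary version.

The law of $X$ is permutation invariant, so $\E X_\psi$ does not depend on the injective map $\psi$. From \eqref{eq:graphs} and \eqref{eq:traffic} we obtain, uniformly in $m$,
\begin{equation}\label{eq:mean}
\frac1N\E\,\Psi_k(\beta X,m)=\frac{\kappa_k}{2k}\beta^k\big(1-q(m)\big)^k+o(1).
\end{equation}

We use two standard properties of these ensembles, see \cite[Sections 2.1 and 4.4]{AGZ10}. There are constants $a,b>0$ such that, for $N$ large, $\mathrm P(\|X\|>3)\leq e^{-aN}$ and
$$\mathrm P\big(|f(X)-\E f(X)|>t\big)\leq b\,e^{-aNt^2}$$
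for every convex function $f$ that is $1$-Lipschitz for the Hilbert--Schmidt norm.

On the set $\{\|X\|\leq3\}$, Theorem \ref{Th:main} gives $|\Psi_k(\beta X,m)|\leq N2^{-k}$ and $\|\nabla_m\Psi(\beta X,m)\|_\infty\leq1$. On the same set, $X\mapsto\Psi(\beta X,m)$ is convex, and it is $O(\sqrt N)$-Lipschitz by \eqref{eq:dPsi} and Lemma \ref{Lem:cov}. By inf-convolution it extends to a convex function $f_m$ on all real symmetric matrices, with the same Lipschitz constant.

The variables $f_m(X)$ and $\Psi_k(\beta X,m)$ have second moments bounded by powers of $N$, uniformly in $m$. So the event $\{\|X\|>3\}$ contributes $o(1)$ to their expectations. Taking $m=0$ in \eqref{eq:mean} shows that $|\kappa_k\beta^k|/(2k)\leq2^{-k}$. Truncating the series at a fixed order, and then letting this order grow, we find that
$$\frac1N\E f_m(X)=\sum_{k\geq2}\frac{\kappa_k}{2k}\beta^k\big(1-q(m)\big)^k+o(1)$$
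uniformly in $m$.

Fix $\varepsilon\in(0,1)$. For each $m$, the probability that $|f_m(X)-\E f_m(X)|$ exceeds $\varepsilon N$ is at most $b\,e^{-a'\varepsilon^2N^2}$, with $a'>0$. We take a union bound over an $\varepsilon$-net of $(-1,1)^N$ for $\|\cdot\|_\infty$, with at most $(3/\varepsilon)^N$ points. On $\{\|X\|\leq3\}$, both $\frac1N\Psi(\beta X,m)$ and the limiting series are $O(1)$-Lipschitz in $m$ for this norm. By the Borel--Cantelli lemma, the supremum in Theorem \ref{Th:random} is almost surely $O(\varepsilon)$ for all large $N$. Letting $\varepsilon$ go to zero along a sequence completes the proof. \qed

\end{document}
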